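# Markov fields with ℓ²-bounded influences are Bernoulli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive, finite-range, invariant Markov random field on any countably infinite group, or on a regular tree, is isomorphic to an IID field whenever its matrix of influences is bounded on $\ell^2$. In particular, the free Ising model on the $d$-regular tree is isomorphic to a Bernoulli shift whenever $(d-1)\tanh^2\beta<1$. This threshold is sharp. The theorem also covers high-temperature Gibbs measures on every countably infinite group and the subcritical Ising model on every infinite Cayley graph.

## 1. Introduction

Let a group $G$ act on a countable set $V\ni o$ in one of two ways.

- **(I)** $G$ is a countably infinite group acting on $V=G$ by left multiplication.
- **(II)** $G$ is the automorphism group of the $d$-regular tree $\mathbb T_d$, $d\ge3$, and $V$ is the vertex set.

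A *field* is a family $(\xi_v)_{v\in V}$ of random variables with $G$-invariant law. It is a *factor of IID* if it is an equivariant measurable function of an IID field. It is *Bernoulli* if this function can be chosen invertible almost everywhere.

### Previous work

Over $\mathbb Z$, mixing Markov chains are Bernoulli (Friedman and Ornstein [FO]). Over amenable groups, every free factor of IID is Bernoulli (Ornstein and Weiss [OW]). Both statements fail for non-amenable groups (Bowen [B2], Popa [Po]).

For non-amenable groups there are isomorphism theorems between IID fields [B3, Se] and entropy formulas for Gibbs measures [Al, AP]. The classification of mixing Markov chains over free groups is Problem 7 in Bowen's survey [B5].

The main test case has been the free Ising model on $\mathbb T_d$. Put $\theta=\tanh\beta$, with $\beta\ge0$.

- It is a factor of IID when $\theta\le(d-1)^{-1}$. Sly showed that it is not when $\theta>(d-1)^{-1/2}$. See Lyons [Ly].
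- Nam, Sly and Zhang [NSZ] proved that it is a factor of IID for large $d$ and $\theta\le c(d-1)^{-1/2}$.
- A recent OpenAI preprint [OA] proves this for all $d\ge3$ and $\theta\le(d-1)^{-1/2}$.

The factor maps of [NSZ, OA] discard an infinite amount of entropy per site. I know of no earlier proof that the model is Bernoulli at any $\beta\neq0$.

### Results

Write $[q]=\{1,\dots,q\}$, with $q\ge2$, and write $|p-p'|$ for total variation distance. Let $S$ be countable and let $Z$ have law $\nu$ on $[q]^S$.

- $\nu$ is *$c$-elliptic*, where $c>0$, if each value of $Z_v$ has conditional probability at least $c$ given any finite set of other coordinates.
- A *tilt* of $\nu$ is a law $\nu'\propto\prod_w\ell_w(z_w)\,\nu$, where the product is finite and each $\ell_w>0$.
- The *influences of $\nu$ are bounded by* a symmetric nonnegative matrix $k$ if, for all tilts $\nu'$, all $u\ne v$ and all $a,b\in[q]$,
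$$\big|\nu'(Z_v\in\cdot\mid Z_u=a)-\nu'(Z_v\in\cdot\mid Z_u=b)\big|\le k(u,v).$$

A *Markov field* is a $[q]$-valued field $X$ such that the law of $X_o$ given all other coordinates is strictly positive and depends on a fixed finite set of them.

**Theorem 1.** *In either setting, let $X$ be a Markov field whose influences are bounded by a matrix $k$ that is a bounded operator on $\ell^2(V)$. Then $X$ is Bernoulli.*

The hypothesis allows several Gibbs measures for the same interaction. For a positive stochastic matrix $P$, let
$$\kappa(P)=\tanh\Big(\tfrac14\max_{a,a',b,b'}\log\frac{P(a,b)P(a',b')}{P(a,b')P(a',b)}\Big)$$
be its Birkhoff coefficient.

**Theorem 2.** *Let $X$ be the stationary Markov chain on $\mathbb T_d$ with a positive reversible transition matrix $P$, and suppose $(d-1)\kappa(P)^2<1$. Then $X$ is $\operatorname{Aut}(\mathbb T_d)$-equivariantly isomorphic to an IID field of one-site entropy*
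$$h=\tfrac d2H(X_u,X_v)-(d-1)H(X_v),\qquad u\sim v.$$
*Two such chains are isomorphic if and only if they have the same $h$.*

For the Ising model, $\kappa=|\theta|$. Together with Sly's result, this gives the following.

**Corollary 3.** *If $(d-1)\theta^2<1$, the free Ising model on $\mathbb T_d$ is Bernoulli, with entropy $\frac d2H(\frac{1+\theta}2,\frac{1-\theta}2)-(\frac d2-1)\log2$. If $(d-1)\theta^2>1$, it is not Bernoulli.*

I do not decide the critical point $(d-1)\theta^2=1$, where [OA] gives a factor of IID.

**Theorem 4.** *In setting (I), the following fields are Bernoulli.*

1. *The Gibbs measure of any invariant finite-range interaction $(\Psi_A)$ with $\sum_{A\ni o}(|A|-1)\operatorname{osc}\Psi_A<2$.*
2. *The zero-field ferromagnetic Ising model on any locally finite Cayley graph of $G$, for every $\beta<\beta_c$.*

### Idea of the proof

As in [NSZ], we observe the spins gradually and try to recover them from the IID innovations of the observations. The new difficulty is to do this while adding almost no entropy.

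We reveal the spins in a random order, blurring each observation with probability $O(\varepsilon)$. Decoding errors then grow at exponential rate $O(1/\varepsilon)$, so about $\tau/\varepsilon$ digits suffice to follow the process for time $\tau$. These digits are needed only at the blurred sites. Their cost is therefore $O(\tau)$ per revealed site, however small $\varepsilon$ is (Section 3).

Section 4 uses this estimate in a back-and-forth construction, in the spirit of Ornstein's proof. Section 5 extracts the auxiliary randomness from $X$ itself.

## 2. Preliminaries

Fields on a common probability space are jointly invariant. We write $\xi\equiv\eta$ if they generate the same $\sigma$-algebra modulo null sets. Each is then an equivariant function of the other. We write $\xi\times\eta$ for a pair of independent fields. The letters $B,C,D$ always denote IID fields, and $H(B)=H(B_o)$. A field is *rigid* if almost surely no $g\neq1$ fixes it.

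**Lemma 5.** *Let $\xi$ be a rigid ergodic field. Let $Z$ be a finite-valued field whose coordinates are independent given $\xi$. Then $(\xi,Z)\equiv\xi\times B$, where $B_o$ may have any countably supported law of entropy $H(Z_o\mid\xi)$.*

*Proof.* Moving the root defines an ergodic measure-preserving equivalence relation on the isomorphism classes of $(\xi,o)$. In (II) this uses unimodularity. By rigidity, each equivalence class is a copy of $V$. By Dye's theorem, the relation contains the orbits of an odometer. This splits $V$ into oriented bi-infinite lines, as a function of $\xi$.

Along the line through $o$, the process $Z$ gives an extension of the odometer. It is conditionally independent, hence conditionally very weak Bernoulli. Thouvenot's relative isomorphism theorem [Th, Ki] says that such an extension is isomorphic, over the base, to the product of the base with a Bernoulli shift. The entropy of that shift is the relative entropy $H(Z_o\mid\xi)$, and by Ornstein's theorem any shift of this entropy will do.

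Apply this isomorphism on every line. The processes on different lines are independent given $\xi$. ∎

This use of lines goes back to Stepin; see [B3].

**Influences.** Conditioning on a coordinate is a limit of tilts. Couple the sites of a finite set $F\not\ni u$ one at a time. This gives, for every tilt,
$$\big|\nu'(Z_F\in\cdot\mid Z_u=a)-\nu'(Z_F\in\cdot\mid Z_u=b)\big|\le\sum_{v\in F}k(u,v).\tag{2.1}$$
The rows of $k$ are square-summable, so the field $X$ of Theorem 1 is mixing. Every field below is built from $X$ and independent IID fields, and is therefore ergodic.

**Lemma 6.** *Let $Z$ be $c$-elliptic with influences bounded by $k$. Obtain each $Y_v$ from $Z_v$ by an independent finite channel whose transition probabilities are at least $c'>0$. Let $A\subset S$. Then the following laws have influences bounded by $k$, and are elliptic with a constant depending only on $c,c'$:*

- *the laws of $Y$, of $(Z,Y)$ and of $Z_A$;*
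- *almost surely, the law of $Z$ given $Y$ and the law of $Z_{S\setminus A}$ given $Z_A$.*

*Proof.* Tilting or conditioning on $Y_w$ or $(Z_w,Y_w)$ amounts to a tilt of $Z_w$, or a limit of tilts, together with a change of the channel at $w$. Channels contract total variation. Both properties pass to weak limits of uniformly elliptic laws. Martingale convergence therefore handles conditioning on infinitely many sites. ∎

**Quantiles.** For a law $\pi$ on $\mathbb R$ or on a finite ordered set, let $Q(\pi,\cdot)$ be its quantile function, and put
$$I(\pi,z,r)=\pi\{z':z'<z\}+r\,\pi\{z\}.$$
If $Z\sim\pi$ and $R$ is an independent uniform variable on $[0,1]$, then $W=I(\pi,Z,R)$ is uniform and $Z=Q(\pi,W)$.

Let $W^1,\dots,W^m$ be countable families of uniform variables, all independent, and independent of a $\sigma$-algebra $\mathcal B$. Define successively
$$T^j_v=Q(r^j_v,W^j_v),\tag{2.2}$$
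where $r_v^j$ is a law on a fixed finite ordered set, determined by $\mathcal B$ and $T^{<j}$. The *cell* of $W_v^j$ is the interval $\{w:Q(r_v^j,w)=T_v^j\}$. Induction on $m$ gives the following.

**Cell property.** *Given $\mathcal B$ and all the $T^j$, the $W^j_v$ are independent and uniform on their cells.*

## 3. Accurate decoding at small entropy cost

No group appears in this section. Let $Z\sim\nu$ be $c$-elliptic on $[q]^S$, with influences bounded by $k$. Constants $K$ depend only on $q,c,\|k\|$ and may change from line to line.

Fix $0<\varepsilon\le\tau\le1/(2q)$ and a positive integer $N$. Give each site three independent uniform variables: a *clock* $U_v$, a *randomizer* $R_v$ and a *dither* $x_v$. The *front* $A=\{v:U_v<\tau\}$ is ordered by the clocks.

**The channel.** For $y\in[1,q]$ and $a\in[q]$, put
$$L_y(a)=\varepsilon+(1-q\varepsilon)(1-|y-a|)_+ .$$
Let $m_x$ have mass $\varepsilon/N$ at each point $1+(j+x)/N$, $0\le j<(q-1)N$. Give it also an atom at each $a\in[q]$, with mass chosen so that $\int(1-|y-a|)_+\,m_x(dy)=1$. These masses are at least $1-2\varepsilon$, and $\int L_y(a)\,m_x(dy)=1$.

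For $v\in A$, draw $Y_v$ independently from $L_y(Z_v)\,m_{x_v}(dy)$. Then $Y_v=Z_v$ with conditional probability at least $1-K\varepsilon$. For a law $p$ on $[q]$, put
$$\pi_{p,x}(dy)=\langle p,L_y\rangle\,m_x(dy),\qquad\pi_p=\int_0^1\pi_{p,x}\,dx.$$

For $t\le\min(\tau,U_v)$, let $p_v(t)$ be the law of $Z_v$ given the clocks and $(Y_u)_{U_u<t}$. Its entries are at least $c$. Conditioning also on the dithers does not change it. For $v\in A$, put $p_v=p_v(U_v)$ and
$$W_v=I(\pi_{p_v,x_v},Y_v,R_v),\qquad\bar W_v=I(\pi_{p_v},Y_v,R_v).$$
Each of $W_v,\bar W_v$ is uniform given the clocks and $(Y_u,R_u,x_u)_{u<v}$. Hence each of the families $W,\bar W$ is IID uniform given the clocks. Comparing Riemann sums with integrals gives
$$|W_v-\bar W_v|\le K/N.\tag{3.1}$$

**Proposition 7.** *There is $K_0=K_0(q,c,\|k\|)$ with the following property. Put $N=\lceil\varepsilon^{-K_0}e^{K_0\tau/\varepsilon}\rceil$ and $t_j=j\tau/N^2$. There are variables $T_v=Q(r_v,W_v)$, $v\in A$, such that*
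$$\mathbb P(T_v\ne Z_v\mid v\in A)\le K\varepsilon\quad\text{for every }v.$$
*When $t_j\le U_v<t_{j+1}$, the law $r_v$ is supported on $[1,q]\cap N^{-1}\mathbb Z$ and is determined by $\nu$ and $(U_u,T_u)_{U_u<t_j}$. The construction commutes with relabelling the sites.*

By Fano's inequality, it follows that, conditionally on $v\in A$,
$$H(Y_v\mid Z_v,x_v)+H(T_v\mid Z_v)\le K\tau+o(1)\qquad(\varepsilon\to0).\tag{3.2}$$

*Proof.* Put $\phi(p,w)=Q(\pi_p,w)$. Suppose $p,p'$ have entries at least $c$. Then $\pi_p$ dominates $c\varepsilon$ times Lebesgue measure on $[1,q]$, and $|\pi_p-\pi_{p'}|\le|p-p'|$. So $\phi$ is $K/\varepsilon$-Lipschitz in each argument. The $L^1$ distance between quantile functions equals that between distribution functions. Therefore
$$\int_0^1|\phi(p,w)-\phi(p',w)|\,dw\le K|p-p'|,\qquad\int_0^1|\phi(p,w)-\phi(p',w)|^2dw\le\frac K\varepsilon|p-p'|^2.\tag{3.3}$$

For finite $\Lambda\subset S$, let $p_v^\Lambda(t,y)$ be the law of $Z_v$ under the tilt by the functions $L_{y_u}$ with $u\in\Lambda$ and $U_u<t$. Changing one $y_u$ to $y_u'$ changes the law of $Z_u$ by at most $K|y_u-y'_u|$, by ellipticity. It does not change the conditional laws given $Z_u$. Thus
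$$|p_v^\Lambda(t,y)-p_v^\Lambda(t,y')|\le K\sum_uk(v,u)|y_u-y'_u|,\tag{3.4}$$
where the sum is over the tilted sites.

Define $\Phi^\Lambda(w)=y$ by visiting $A\cap\Lambda$ in order and setting $y_v=\phi(p_v^\Lambda(U_v,y),w_v)$. Set $y_v=0$ elsewhere.

**Step 1: the effect of changing one input.** Let $\Pi_v$ be the projection on coordinate $v$. For a matrix $M$, define
$$\mathcal L_vM=K(\Pi_vkM+Mk\Pi_v)+\frac K\varepsilon\Pi_vkMk\Pi_v,\qquad\mathcal L=\sum_v\mathcal L_v.$$
These maps preserve the entrywise order, and $\|\mathcal LM\|\le(K/\varepsilon)\|M\|$ in operator norm. In particular,
$$\Big\|\sum_ue^{s\mathcal L}\Pi_u\Big\|=\|e^{s\mathcal L}\mathrm{Id}\|\le e^{Ks/\varepsilon}.\tag{3.5}$$

Run $\Phi^\Lambda$ on two inputs that differ only at $u$. Condition on $U_u=s<t\le\tau$, and on the clocks and inputs up to time $s$. Assume that the later inputs are IID uniform and independent of the clocks. Let $\alpha_v$ be the absolute difference of the two outputs at $v$ if $U_v<t$, and $0$ otherwise. We claim that, entrywise,
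$$\mathbb E[\alpha\alpha^{\mathsf T}]\le\alpha_u^2\;e^{2(t-s)\mathcal L}\Pi_u.\tag{3.6}$$

First fix all the clocks and fill in $\alpha$ site by site. By (3.3) and (3.4), the new entry $\alpha_v$ has conditional mean at most $K(k\alpha)_v$ and conditional second moment at most $K(k\alpha)_v^2/\varepsilon$. So visiting $v$ replaces $M=\mathbb E[\alpha\alpha^{\mathsf T}]$ by at most $(1+\mathcal L_v)M$.

Now expand the ordered product of these operators and average over the later clocks. Any $n$ given distinct sites arrive during $(s,t)$ in a given order with probability at most $(2(t-s))^n/n!$. This proves (3.6).

For a function $g$ of the inputs, write $\|\nabla g\|^2=\sum_u\int|\partial_ug|^2dw$. Changing $w_u$ by $\eta$ gives $\alpha_u\le K|\eta|/\varepsilon$. So (3.5), (3.6) and Fatou's lemma give
$$\mathbb E\|\nabla\Phi_v^\Lambda\|^2\le K\varepsilon^{-2}e^{K\tau/\varepsilon}\quad\text{for all }v,\Lambda.\tag{3.7}$$

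We expand functions of the inputs in products of the functions $\chi_j(w)=\sqrt2\cos(\pi jw)$, $j\ge1$, of distinct coordinates. The *degree* of a product is its number of factors. The projection $g_{\le n}$ on degree at most $n$ satisfies
$$\|g-g_{\le n}\|_2\le n^{-1/2}\|\nabla g\|,\qquad\|\nabla g_{\le n}\|\le\|\nabla g\|.\tag{3.8}$$

**Step 2: $\bar W$ determines $Y$.** This step is related to the chaos criterion for strong solutions of Veretennikov and Krylov [VK].

Let $\Lambda$ run through an exhaustion of $S$. By (3.7), almost surely $\liminf_\Lambda\|\nabla\Phi_v^\Lambda\|<\infty$ for all $v$. Fix such clocks.

Put $\tilde Y_u=(Y_u,R_u1_{\{Y_u\in\mathbb Z\}})$. Let $\mathcal F_{<u}$ and $\mathcal F_{\le u}$ be generated by the $\tilde Y_v$ with $v<u$ and $v\le u$ respectively. Then $\mathcal F_{\le u}$ is generated by $\mathcal F_{<u}$ and the independent variable $\bar W_u$.

Define $\mathcal F^\Lambda_{<u}$, $\mathcal F^\Lambda_{\le u}$ and $\bar W^\Lambda_u$ in the same way, using only the observations in $\Lambda$. The $\bar W_u^\Lambda$ are IID uniform and generate this finite filtration. Also $Y_v=\Phi_v^\Lambda(\bar W^\Lambda)$ for $v\in A\cap\Lambda$, and $\bar W^\Lambda_u\to\bar W_u$ almost surely.

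We first show that every $f\in L^2(\tilde Y)$ has the orthogonal expansion
$$f=\mathbb Ef+\sum_{u\in A}\sum_{j\ge1}f_{u,j}\,\chi_j(\bar W_u),\qquad f_{u,j}=\mathbb E[f\chi_j(\bar W_u)\mid\mathcal F_{<u}].\tag{3.9}$$
The inner sum equals $\mathbb E[f\mid\mathcal F_{\le u}]-\mathbb E[f\mid\mathcal F_{<u}]$. By density, we may assume that $f$ is bounded and depends on a finite set $F$ of sites.

For $\Lambda\supset F$, the function $f-\mathbb Ef$ is the sum of its martingale differences in the finite filtration. By (2.1), the difference at $u\notin F$ is at most $2\|f\|_\infty\sum_{v\in F}k(u,v)$ in absolute value. This bound is square-summable in $u$ and independent of $\Lambda$. Letting $\Lambda\uparrow S$ proves (3.9).

Next suppose that $f$ is a weak $L^2$ limit, along a subsequence, of functions $f^\Lambda(\bar W^\Lambda)$ of degree at most $n$. We claim that $f$ is $\bar W$-measurable. This is clear for $n=0$. For $n\ge1$, the coefficient $f_{u,j}$ is the weak limit of
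$$\mathbb E[f^\Lambda\chi_j(\bar W_u^\Lambda)\mid\mathcal F_{<u}^\Lambda],$$
because $\chi_j(\bar W_u^\Lambda)$ converges boundedly and the conditional expectation operators converge strongly. These functions have degree at most $n-1$. Induction and (3.9) prove the claim.

By (3.8), $Y_v$ lies within $O(n^{-1/2})$ of such a weak limit, for every $n$. Hence $Y=\Phi(\bar W)$ for a measurable map $\Phi$.

Finally, put $\bar W_u^\Lambda=R_u$ for $u\in A\setminus\Lambda$. The families $\bar W^\Lambda$ then have the law of $\bar W$ and converge to it coordinatewise. Approximation by continuous functions gives $f(\bar W^\Lambda)\to f(\bar W)$ in $L^2$ for every $f\in L^2$. Consequently, as functions of the input,
$$\Phi_v^\Lambda\to\Phi_v\quad\text{and}\quad p_v^\Lambda(t,\Phi^\Lambda)\to p_v(t)\qquad\text{in }L^2.\tag{3.10}$$
In particular, $p_v(t)$ depends only on the clocks and inputs before time $t$.

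**Step 3: replacing $\bar W$ by $W$.** We use the fact that the two noises share a filtration, as in Tsirelson's work [Ts]. Fix the clocks, and let $\rho=K/N$ be the bound in (3.1). We claim that a function $g$ of finitely many inputs and of degree at most $n$ satisfies
$$\|g(\bar W)-g(W)\|_2\le\sqrt2\,n\rho\,\|\nabla g\|.$$

Write $g=\mathbb Eg+\sum_vg_v$, where $g_v=\sum_{j\ge1}g_{v,j}(w_{<v})\chi_j(w_v)$. The terms $g_v(\bar W)-g_v(W)$ are martingale differences for the joint filtration, so they are orthogonal. Split each term by first changing the input at $v$ and then the earlier inputs.

The first part has second moment at most $2\rho^2\|\partial_vg_v\|_2^2$. Indeed, for $|w-w'|\le\rho$,
$$|\psi(w)-\psi(w')|^2\le\rho\int_{|s-w|\le\rho}\psi'(s)^2ds.$$
The second part has second moment $\sum_j\|g_{v,j}(\bar W)-g_{v,j}(W)\|_2^2$, and each $g_{v,j}$ has degree at most $n-1$.

By Parseval, both $\sum_v\|\partial_vg_v\|_2^2$ and $\sum_{v,j}\|\nabla g_{v,j}\|^2$ are at most $\|\nabla g\|^2$. Induction on $n$ and Minkowski's inequality prove the claim.

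Apply the claim to $(\Phi_v^\Lambda)_{\le n}$ with $n=\lceil N^{2/3}\rceil$. By (3.7), (3.8) and (3.10),
$$\mathbb E\big[|Y_v-\Phi_v(W)|^2;\,v\in A\big]\le KN^{-2/3}\varepsilon^{-2}e^{K\tau/\varepsilon}.\tag{3.11}$$

**Step 4: the decoder.** We first define the decoder on the input $\bar W$. Recursively in $j$, for $t,U_v\in[t_j,t_{j+1})$, put
$$\hat p_w(t)=\mathbb E\big[p_w(t_j)\mid U,(\bar T_u)_{U_u<t_j}\big],\qquad\bar T_v=N^{-1}\big\lfloor N\phi(\hat p_v(U_v),\bar W_v)\big\rfloor.$$
Here $w$ is any site with $U_w\ge t$. The estimate $\hat p_w(t)$ uses only the clocks before $t_j$, so the rule has the required form. Let
$$e(t)=\sup_v\mathbb E\big[|p_v(t)-\hat p_v(t)|^2\mid U_v\ge t\big].$$

Fix $t\in[t_j,t_{j+1})$. Summing martingale differences in finite volume and passing to the limit gives
$$\mathbb E\big[|p_v(t)-p_v(t_j)|^2\mid U\big]\le K\sum_{u:\,t_j\le U_u<t}k(u,v)^2.$$
The right side has mean at most $KN^{-2}$.

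Next, $\mathbb E|p_v(t_j)-\hat p_v(t_j)|^2$ is at most a constant times the expected conditional variance of $p_v(t_j)$. By Step 2 and the cell property, the Efron–Stein inequality applies. It bounds this variance by the sum, over $u$ with $U_u<t_j$, of the mean squared change in $p_v(t_j)$ when $\bar W_u$ is resampled within its cell.

Let $\alpha_u$ be the resulting change in $Y_u$. The function $\phi(\hat p_u(U_u),\cdot)$ varies by at most $1/N$ on the cell. So (3.3) gives
$$\mathbb E[\alpha_u^2\mid U_u=s]\le K\big(e(s)/\varepsilon+N^{-2}\big).$$

The cell of $u$ does not depend on later clocks or inputs, so (3.6) applies to this resampling in each finite $\Lambda$. The resampled input has the same law as $\bar W$, so (3.10) lets us pass to the limit for each fixed $u$. By (3.4), the contribution of $u$ is at most
$$K\int_0^t\big(e(s)/\varepsilon+N^{-2}\big)\,\big[k\,(e^{2(t-s)\mathcal L}\Pi_u)\,k\big](v,v)\,ds.$$
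Sum over $u$, using (3.5) and $\mathbb P(U_v\ge t)\ge1/2$. We obtain
$$e(t)\le KN^{-2}+\frac K\varepsilon\int_0^te^{K(t-s)/\varepsilon}\big(e(s)+N^{-2}\big)\,ds.$$
Gronwall's inequality gives $e(t)\le KN^{-2}e^{Kt/\varepsilon}$. By (3.3),
$$\mathbb E\big[|\bar T_v-\Phi_v(\bar W)|^2\mid v\in A\big]\le K\varepsilon^{-1}N^{-2}e^{K\tau/\varepsilon}.\tag{3.12}$$

Let $T$ be the output of the same rule on the input $W$. Since $(U,W)$ and $(U,\bar W)$ have the same law, (3.12) also holds for $T_v-\Phi_v(W)$. Combine this with (3.11), using $\mathbb P(v\in A)\ge\varepsilon$. For $K_0$ large,
$$\mathbb E[|T_v-Y_v|^2\mid v\in A]\le K\varepsilon.$$
If $T_v\ne Z_v$, then $Y_v\ne Z_v$, or $T_v\notin\mathbb Z$, or $|T_v-Y_v|\ge1$. Each of these events has conditional probability at most $K\varepsilon$. ∎

## 4. An isomorphism with auxiliary randomness

An *environment* $\mathcal E$ is an IID field with a uniform component. It is rigid.

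A *stack* over $\mathcal E$ is a finite sequence $\mathbf Z=(Z^1,\dots,Z^m)$ of fields, called *layers*. Layer $Z^i$ takes values in a finite ordered alphabet on an $\mathcal E$-measurable set $S^i$, and is blank elsewhere. We require that, for some constant $c>0$, the law of $Z^i$ on $S^i$ given $(\mathcal E,Z^{<i})$ is almost surely $c$-elliptic with influences bounded by $k$.

**Theorem 8.** *For every stack and every $\delta>0$, there are IID fields $B,C,D$ with $H(D)<\delta$ and*
$$(\mathcal E,\mathbf Z)\times C\times D\equiv\mathcal E\times C\times B.$$

### Innovations and codes

A *slot* is a pair $(i,v)$ with $v\in S^i$. Each slot carries a clock $U^i_v$ and a randomizer $R_v^i$. Given $(\mathcal E,\mathbf Z)$, all of these are independent and uniform. Slots are ordered first by layer and then by clock.

Let $p_v^i$ be the law of $Z_v^i$ given $\mathcal E$, the clocks, and the values at earlier slots. The *innovations*
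$$W_v^i=I(p_v^i,Z_v^i,R_v^i)$$
are IID uniform given $\mathcal E$ and the clocks.

A *code* $\mathbf T$ is a sequence of fields of the form (2.2), built equivariantly from the innovations with $\mathcal B=\sigma(\mathcal E)$. We use three operations.

**Joining.** If $\mathbf T$ and $\mathbf T'$ are codes, then so is $(\mathbf T,\mathbf T')$, with the lexicographic order on symbols. By the cell property, each layer of $\mathbf T'$ has independent coordinates given $\mathcal E$, $\mathbf T$ and the earlier layers of $\mathbf T'$. Lemma 5 gives
$$(\mathcal E,\mathbf T,\mathbf T')\equiv(\mathcal E,\mathbf T)\times B,\tag{4.1}$$
with $B$ finite-valued.

**Slicing.** Choose a layer and cut $[0,1]$ into finitely many intervals. Add to the environment the index of the interval containing each clock. Pad with fresh variables off the support, so that the added field is IID. Replace the layer by its restrictions to the resulting slices, in order, and rescale the clocks.

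By Lemma 6, the result is a stack. The order of the slots and the innovations are unchanged. Codes remain codes.

**Approximating a rule.** Say that $\mathcal B_n$ *approximates* $\mathcal B$ if $\mathbb E[f\mid\mathcal B_n]\to f$ for every $f\in L^2(\mathcal B)$.

Suppose that $T^j_v=Q(r^j_v,W^j_v)$, where $r^j$ is determined by $\mathcal B^j$ and $T^{<j}$, and $W_v^j$ is uniform and independent of $r_v^j$. Let $\mathcal B_n^j$ approximate $\mathcal B^j$, and define
$$T^j_{n,v}=Q\big(\mathbb E[r_v^j\mid\mathcal B_n^j,T_n^{<j}],\,W_v^j\big).\tag{4.2}$$
Then $T_{n,v}^j\to T_v^j$ in probability. Indeed, by induction $(\mathcal B_n^j,T_n^{<j})$ approximates $(\mathcal B^j,T^{<j})$, and $W_v^j$ is almost surely interior to its cell.

The same induction works if $W_v^j$ is replaced by variables converging to it in probability, or if the outputs are altered with probability tending to zero.

### The two moves

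An *extension of cost $h$* is a stack $\mathbf Z'$ over $\mathcal E'=\mathcal E\times C$ such that $\mathbf Z_o$ is a function of $\mathbf Z'_o$ and
$$(\mathcal E',\mathbf Z')\equiv(\mathcal E,\mathbf Z)\times C\times D,\qquad H(D)=h.$$
The first move makes a code nearly determine the stack. The second makes the stack nearly determine a code.

**Lemma 9.** *Let $\mathbf T$ be a code for $\mathbf Z$, and let $\gamma>0$. There is an extension of cost less than $\gamma$ with the following properties. The old slots are identified with some of the new slots, respecting the order of the old layers.*

*(a) Applying the rule of $\mathbf T$ to the new innovations gives a code $\tilde{\mathbf T}$ with $\mathbb P(\tilde{\mathbf T}_o\ne\mathbf T_o)<\gamma$.*

*(b) The extension has a code $\mathbf T^*$, indexed by the old slots, with $\mathbb P(\mathbf T_o^*\ne\mathbf Z_o)<\gamma$ and $H(\mathbf T_o^*\mid\mathcal E',\mathbf Z)<\gamma$.*

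*Proof.* **One front.** Consider a layer $Z$, and let $\mathcal A$ be generated by the environment and the earlier layers. Apply Section 3 to the law of $Z$ given $\mathcal A$.

Slice the layer into the front $A$ and the rest. Add the dithers to the environment, and insert the layer $Y$ just before $Z_A$. The slots of $Y$ inherit the old clocks and randomizers, and are identified with the old slots. The slots of $Z_A$ receive fresh clocks and randomizers.

This is a stack by Lemma 6. By Lemma 5 and (3.2), it is an extension of cost at most $(K\tau+o(1))\,\mathbb P(o\in A)$.

The innovations of $Y$ are the variables $W_v$ of Section 3. They converge in probability to the old innovations as $\varepsilon\to0$. To see this, note that the new posterior $p_v$ is the conditional expectation of the old one given $\mathcal A$, the clocks and $Y_{<v}$. Also $Y_u=Z_u$ with probability tending to one. So the posteriors converge, while the channel converges to the identity.

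Proposition 7 gives a decoder for $Z_A$ that reads the exact clocks. By (4.2), we may replace the clocks by their positions in a sufficiently fine grid refining $(t_j)$. Slice $Y$ along this grid.

We obtain a decoder $T^*$ on $A$ that satisfies the definition of a code, except that it also reads $\mathcal A$. Per site of $A$, its error probability is at most $K\varepsilon$, and its conditional entropy given $Z$ is at most $K\tau+o(1)$.

**All layers.** For each old layer $i$, fix $\tau_i$ so small that $K\tau_i<\gamma/(4m)$. Treat a front as above, then a front of the rest, and so on, $J_i$ times. The constant $K$ is the same each time, because slicing preserves $q$, $c$ and $k$. Let $T^*$ be constant on the final remainder, which has density at most $(1-\tau_i)^{J_i}$.

The fronts of a layer are disjoint. So the cost bound and the two bounds in (b) hold strictly, provided each $J_i$ is large and each front has a small enough $\varepsilon$. The same is true of (a), by Lusin's theorem: the old and new innovations are close in probability and have the same joint law with $\mathcal E$.

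It remains to stop the decoders from reading earlier parts of $\mathbf Z$. The innovations and decoder of a front do not depend on the parameters used for earlier fronts or layers. This is because the earlier inserted layers are generated from already revealed values of $\mathbf Z$ and independent noise. We may therefore choose the parameters from last to first.

Suppose all decoders after the current front have been fixed, and read $\mathbf Z$ only up to this front. By (4.2), they can read $T^*$ on this front in place of $Z$. The change in their outputs is as unlikely as we wish, provided $T^*$ is accurate enough here. Choose $\varepsilon$ for this front accordingly. On entering layer $i$, remove the dependence on its remainder in the same way, by choosing $J_i$ large.

There are finitely many substitutions, and each affects only outputs whose finite alphabets are already fixed. So the strict error and entropy bounds can be preserved. At the end, $\mathbf T^*$ reads only the environment and its own earlier layers. It is therefore a code. ∎

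**Lemma 10.** *Let $\mathbf T$ be a code for $\mathbf Z$, and let $\gamma>0$. There is an extension of cost less than $H(\mathbf T_o\mid\mathcal E,\mathbf Z)+\gamma$ for which $\mathbf T$ is still a code, and which determines a field $\hat{\mathbf T}$ with $\mathbb P(\hat{\mathbf T}_o\ne\mathbf T_o)<\gamma$.*

*Proof.* Cut each layer into $2^n$ equal slices. At a slot $(i,v)$, let $\bar p$ be the law of $Z_v^i$ given the new environment and all earlier slices. By martingale convergence, $\bar p\to p_v^i$ as $n\to\infty$.

Define $\hat{\mathbf T}$ successively. Put $\hat r=\mathbb E[r_v^i\mid\mathcal E,\hat T^{<i}]$. Let $\lambda(\cdot\mid z)$ be the law of $Q(\hat r,I(\bar p,z,R))$ for uniform $R$, mixed with weight $1/n$ with the uniform law on the alphabet of $T^i$. Set
$$\hat T_v^i=Q\big(\lambda(\cdot\mid Z_v^i),R_v^i\big).$$
Except with probability $O(1/n)$, this equals $Q(\hat r,I(\bar p,Z_v^i,R_v^i))$. So $\hat{\mathbf T}_o\to\mathbf T_o$ in probability, by (4.2).

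Replace each symbol $Z_v^i$ by $(Z_v^i,\hat T_v^i)$, ordered lexicographically. The channel $\lambda$ is bounded below, and is determined by the environment and the earlier slices. By Lemma 6, the result is a stack.

As the new randomizer, take the relative position of $R_v^i$ in its cell. The conditional law of the new symbol given the past is $p_v^i(z)\lambda(t\mid z)$. It follows that the new innovation is exactly $W_v^i$. Hence $\mathbf T$ is still a code.

Each slice of $\hat{\mathbf T}$ has independent coordinates given the new environment, $\mathbf Z$ and the earlier slices. By Lemma 5 and the chain rule, the cost is at most $H(\hat{\mathbf T}_o\mid\mathcal E,\mathbf Z)$. This tends to $H(\mathbf T_o\mid\mathcal E,\mathbf Z)$. ∎

### Proof of Theorem 8

Start with $(\mathcal E_0,\mathbf Z_0)=(\mathcal E,\mathbf Z)$ and the constant code $\mathbf T_0$. At stage $n$, apply Lemma 9, put $\mathbf T_n=(\tilde{\mathbf T}_{n-1},\mathbf T^*)$, and then apply Lemma 10. Call the result $(\mathcal E_n,\mathbf Z_n)$.

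We maintain finite-valued IID fields $B_n=(B_n^1,\dots,B_n^n)$ with
$$(\mathcal E_n,\mathbf T_n)\equiv\mathcal E_n\times B_n^1\times\dots\times B_n^n.$$
They are defined right after Lemma 9 is applied. To get the first $n-1$, apply to $(\mathcal E_{n-1},\tilde{\mathbf T}_{n-1})$ the map that produced $B_{n-1}$ from $(\mathcal E_{n-1},\mathbf T_{n-1})$. These two pairs have the same law. The last field comes from (4.1). Independence from the enlarged environments holds because the innovations are independent of them.

By Fano's inequality and approximation by functions of finitely many coordinates, we can choose the successive values of $\gamma$ so that the following hold.

1. The total cost is less than $\delta$. Indeed, Lemma 10 makes $H(\mathbf T_{n,o}\mid\mathcal E_n,\mathbf Z_n)$ as small as we like, and the next use of Lemma 9 increases it as little as we like.
2. With probability at least $1-2^{-n}$, the symbol $\mathbf Z_{n-1,o}$ equals a function $f_n$ of $\mathcal E_n$ and finitely many coordinates of $B_n$. This uses Lemma 9(b).
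3. With probability at least $1-2^{-n}$, the symbol $B_{n,o}$ equals a function of $(\mathcal E_n,\mathbf Z_n)$. This uses Lemma 10.
4. The probabilities that later stages change one of the first $n$ fields, at $o$ or at a coordinate read by $f_n$, sum to at most $2^{-n}$. This uses Lemma 9(a), and imposes finitely many conditions at each stage.

By item 4, each $B_n^j$ converges almost surely at every site to a field $B^j$. The field $B=(B^j)_{j\ge1}$ is IID and independent of $\mathcal E_\infty=\bigvee_n\mathcal E_n$.

By items 2 and 4, every $\mathbf Z_n$ is determined by $(\mathcal E_\infty,B)$. By items 3 and 4, $B$ is determined by $\mathcal E_\infty$ and the $\mathbf Z_n$.

Let $C$ and $D$ collect the IID fields added in all the extensions. Then $H(D)<\delta$ and $\mathcal E_\infty=\mathcal E\times C$, and
$$(\mathcal E,\mathbf Z)\times C\times D\equiv\big(\mathcal E_\infty,(\mathbf Z_n)_n\big)\equiv\mathcal E\times C\times B.\qquad∎$$

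## 5. Proof of Theorem 1

We now draw $\mathcal E$, $C$ and $D$ from $X$ itself. We use markers, a classical device that also appears in [Se].

**Markers.** We choose equivariant finite windows $F_v\ni v$. They contain the Markov neighbourhood of $v$, and $u\in F_v$ if and only if $v\in F_u$. We also choose a pattern on $F_v\setminus\{v\}$, and call $v$ a *centre* if this pattern occurs. We need:

> In no configuration does one centre lie in the window of another.

In (I), take $F_v=v\Sigma^2$ for a large finite symmetric set $\Sigma\ni1$. Choose a $\{1,2\}$-valued pattern uniformly at random. For $g\in\Sigma^2\setminus\{1\}$, the windows $F_1$ and $F_g$ share a translate of $\Sigma$. Compatibility of centres at $1$ and $g$ therefore imposes at least $(|\Sigma|-2)/3$ equalities on disjoint pairs of pattern entries. A union bound over the at most $|\Sigma|^2$ choices of $g$ shows that a suitable pattern exists.

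In (II), take balls of a large radius $r\ge3$. Put the symbol 1 at distance one and the symbol 2 at distances $2,\dots,r$. A second centre in the ball would have a neighbour at distance between $2$ and $r$ from the first, which is impossible.

Changing values at centres does not change the set of centres. Let $X^0$ be $X$ with the value at each centre replaced by a new symbol $*$. By the Markov property, the erased values are IID given $X^0$, with a fixed positive law. In particular, $h_0=H(X_o\mid X^0)>0$.

**$X^0$ is rigid.** In (I), fix $g\ne1$. For any $v$, we can prescribe four values so that neither $v$ nor $gv$ is a centre and $X_v\ne X_{gv}$. There are infinitely many disjoint such prescriptions. By ellipticity, one of them almost surely occurs.

In (II), a nontrivial automorphism moves an end. It therefore maps some half-tree $\mathbb H$ onto a half-tree $\mathbb H'$ at distance more than $10r$ from it. If it fixes $X^0$, the two half-trees have equally many centres at each depth.

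Choose $n$ sites at one depth in $\mathbb H$, at mutual distance more than $10r$. Condition on $X$ outside the balls of radius $3r$ around them. At this depth, the count in $\mathbb H'$ is now fixed, and the count in $\mathbb H$ is a constant plus $n$ independent terms.

Each term is uniformly nondegenerate: filling the ball with 2's, and then changing the neighbours of its middle to 1, changes the count by one. By the Kolmogorov–Rogozin inequality, the two counts agree with probability $O(n^{-1/2})$. There are countably many pairs of half-trees, so $X^0$ is rigid. Counting one symbol instead shows that every nonconstant finite-valued IID field is rigid.

**Applying Theorem 8.** Let $\mathcal E$ be a uniform IID field independent of $X$. Let $M$ be the set of sites whose label is the smallest in their window. It has density $s=1/|F_o|$, and no site of $M$ lies in the window of another.

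Let $Z$ be the restriction of $X$ to $V\setminus M$. This is a stack with one layer. Let $X^-$ be $X$ with only the centres in $M$ erased.

The pair $(\mathcal E,X^-)$ determines both $Z$ and $X^0$. The coordinates of $X^-$ are independent given $(\mathcal E,Z)$, and also given $(\mathcal E,X^0)$. Applying Lemma 5 twice gives
$$(\mathcal E,Z)\times D_1\equiv(\mathcal E,X^-)\equiv\mathcal E\times X^0\times D_2,\qquad H(D_2)=(1-s)h_0.$$
Theorem 8 with $\delta=sh_0$ now gives
$$(\mathcal E\times C)\times X^0\times D_2\times D\equiv(\mathcal E\times C)\times B\times D_1,\qquad H(D_2)+H(D)<h_0.\tag{5.1}$$
Lemma 5 over $X^0$ also gives
$$X\equiv X^0\times D_2\times D\times D_3,\tag{5.2}$$
for new copies of $D_2$ and $D$. Here $D_3$ may have any finite-valued marginal of entropy $h_0-H(D_2)-H(D)>0$.

If $G$ is a countable amenable group, (5.1) and (5.2) show that $X$ is a free factor of IID. It is then Bernoulli by [OW].

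Otherwise, we can choose $D_3$ so that it factors onto a uniform IID field.

- In (I), this is Bowen's theorem that all nontrivial Bernoulli shifts over a non-amenable group factor onto each other [B4].
- In (II), take $D_3=D'\times D''$ with both factors nontrivial. The field $D'$ is rigid, and its rerooting relation is ergodic and treeable, of cost $d/2>1$. By [GL], such a relation contains the orbits of a free action of the free group $\mathbb F_2$. Apply Bowen's factor map to $D''$ on each orbit.

Relation (5.1) depends only on the joint law of its independent inputs. We may therefore realize $\mathcal E\times C$ as a factor of the field $D_3$ in (5.2). Given $D_3$, the resulting field $(B,D_1)$ has its fixed IID law and determines $(X^0,D_2,D)$. Hence
$$X\equiv D_3\times B\times D_1,$$
and $X$ is Bernoulli. ∎

## 6. Applications

*Proof of Theorem 2.* Under any tilt, the spins along the path from $u$ to $v$ form a Markov chain. Its transition matrices are obtained from $P$ by rescaling rows and columns.

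Two laws whose log-likelihood ratio has oscillation at most $\Delta$ are at total variation distance at most $\tanh(\Delta/4)$. So each step contracts total variation by $\kappa=\kappa(P)$. We may therefore take $k(u,v)=\kappa^{\operatorname{dist}(u,v)}$.

Orient the tree towards an end. Let $\omega>0$ be multiplied by $(d-1)^{-1/2}$ at each step from parent to child. Among the vertices at distance $n$ from $u$, at most $(d-1)^{n-j}$ are reached by exactly $j$ upward steps. Each has weight $(d-1)^{j-n/2}\omega(u)$. Schur's test gives
$$\|k\|\le\sum_{n\ge0}(n+1)\big(\kappa\sqrt{d-1}\big)^n<\infty.$$
By Theorem 1, $X\equiv B$ for an IID field $B$.

To compute $H(B)$, view $\mathbb T_d$ as the Cayley graph of $\langle s_1,\dots,s_d\mid s_i^2=1\rangle$. The even words form a free group of rank $d-1$, with basis $s_1s_i$, $i\ge2$. Over this group, $B$ is a Bernoulli shift of entropy $2H(B)$. This entropy is finite, because the action has a finite generator [KL].

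The pairs $(X_g,X_{gs_1})$ form a Markov chain over the same group. Let $H_j$ be the entropy of $j$ consecutive spins, so that $H_4=3H_2-2H_1$. Bowen's $f$-invariant [B1] and its formula for Markov chains [B2] give
$$2H(B)=(d-1)H_4-(2d-3)H_2=dH_2-2(d-1)H_1=2h.$$
This also shows that $h$ is an isomorphism invariant.

Finally, take two chains with the same $h$. In Section 5, use the same law for $D'$, of sufficiently small entropy, for both. Each chain is then isomorphic to $D'$ times an IID field of entropy $h-H(D')$. The field $D'$ supplies lines as in Lemma 5. Ornstein's theorem on each line gives the isomorphism. ∎

*Proof of Theorem 4.* (1) Tilts change only the one-site terms of the interaction. Whatever those terms are, Dobrushin's matrix is bounded off the diagonal by
$$\mathsf M(u,v)=\tfrac12\sum_{A\ni u,v}\operatorname{osc}\Psi_A$$
[Ge, Proposition 8.8]. Put $\mathsf M(v,v)=0$. This matrix is symmetric, with row sums less than one. Dobrushin's comparison theorem [Ge, Theorem 8.20] bounds the influences by $k=\sum_{n\ge1}\mathsf M^n$, which is bounded on $\ell^2$.

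(2) Ding, Song and Sun [DSS] proved that every finite ferromagnetic Ising model satisfies
$$\langle\sigma_v\rangle_{g+b}-\langle\sigma_v\rangle_{g-b}\le\langle\sigma_v\rangle_b-\langle\sigma_v\rangle_{-b}$$
for any real external field $g$ and any field $b$ with values in $[0,\infty]$. Take $b=\infty$ at $u$ and $b=0$ elsewhere, and pass to infinite volume. The influences are then bounded by the zero-field two-point function $k(u,v)=\langle\sigma_u\sigma_v\rangle$.

For $\beta<\beta_c$, this symmetric matrix has bounded row sums [ABF, DT], so it is bounded on $\ell^2$. Theorem 1 applies in both cases. ∎

## References

[ABF] M. Aizenman, D. Barsky, R. Fernández, *The phase transition in a general class of Ising-type models is sharp*, J. Stat. Phys. 47 (1987).

[Al] A. Alpeev, *Random ordering formula for sofic and Rokhlin entropy of Gibbs measures*, arXiv:1705.08559.

[AP] T. Austin, M. Podder, *Gibbs measures over locally tree-like graphs and percolative entropy over infinite regular trees*, J. Stat. Phys. 170 (2018).

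[B1] L. Bowen, *A measure-conjugacy invariant for free group actions*, Ann. of Math. 171 (2010).

[B2] L. Bowen, *Non-abelian free group actions: Markov processes, the Abramov–Rohlin formula and Yuzvinskii's formula*, Ergodic Theory Dynam. Systems 30 (2010).

[B3] L. Bowen, *Every countably infinite group is almost Ornstein*, arXiv:1103.4424.

[B4] L. Bowen, *Finitary random interlacements and the Gaboriau–Lyons problem*, Geom. Funct. Anal. 29 (2019).

[B5] L. Bowen, *Examples in the entropy theory of countable group actions*, arXiv:1704.06349.

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023).

[DT] H. Duminil-Copin, V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model*, Comm. Math. Phys. 343 (2016).

[FO] N. Friedman, D. Ornstein, *On isomorphism of weak Bernoulli transformations*, Adv. Math. 5 (1970).

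[Ge] H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.

[GL] D. Gaboriau, R. Lyons, *A measurable-group-theoretic solution to von Neumann's problem*, Invent. Math. 177 (2009).

[Ki] J. Kieffer, *A simple development of the Thouvenot relative isomorphism theory*, Ann. Probab. 12 (1984).

[KL] D. Kerr, H. Li, *Bernoulli actions and infinite entropy*, Groups Geom. Dyn. 5 (2011).

[Ly] R. Lyons, *Factors of IID on trees*, Combin. Probab. Comput. 26 (2017).

[NSZ] D. Nam, A. Sly, L. Zhang, *Ising model on trees and factors of IID*, arXiv:2012.09484.

[OA] OpenAI, *The sharp factor-of-IID threshold for the free Ising model on regular trees*, preprint, September 2026, github.com/openai/math.

[OW] D. Ornstein, B. Weiss, *Entropy and isomorphism theorems for actions of amenable groups*, J. Analyse Math. 48 (1987).

[Po] S. Popa, *Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions*, J. Inst. Math. Jussieu 5 (2006).

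[Se] B. Seward, *Bernoulli shifts with bases of equal entropy are isomorphic*, J. Mod. Dyn. 18 (2022).

[Th] J.-P. Thouvenot, *Quelques propriétés des systèmes dynamiques qui se décomposent en un produit de deux systèmes dont l'un est un schéma de Bernoulli*, Israel J. Math. 21 (1975).

[Ts] B. Tsirelson, *Triple points: from non-Brownian filtrations to harmonic measures*, Geom. Funct. Anal. 7 (1997).

[VK] A. Veretennikov, N. Krylov, *On explicit formulas for solutions of stochastic equations*, Math. USSR-Sb. 29 (1976).
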